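\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage[hidelinks]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\scal}{R}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\nS}{\nabla^\Sigma}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cQ}{\mathcal Q}
\newcommand{\cR}{\mathcal R}

\title{A sharp and solvable Bochner formula for scalar curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
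We find the optimal constants in Hirsch's universal Bochner formula and extend it from the Gram--Schmidt frame of a map to its polar frame. For the polar frame we solve the associated PDE system weakly on closed manifolds, for every metric and in every dimension, and we prove the Bochner inequality across the degenerate set.
\end{abstract}

\maketitle

\section{Introduction}

Minimal hypersurfaces \cite{SY79}, harmonic spinors \cite{GL} and harmonic functions \cite{Stern} each detect scalar curvature. Hirsch \cite{Hirsch} found one pointwise formula that has the features of all three. It applies to solutions of a nonlinear system with linearly independent differentials, and he left open whether this system can be solved.

We show that the formula holds for a second frame, and that for this frame weak solutions always exist.

Let $u=(u_1,\dots,u_s)$ be a submersion on $(M^n,g)$ with fibers $\Sigma$, and let $J=|du_1\wedge\dots\wedge du_s|$. An orthonormal frame $e_1,\dots,e_s$ normal to the fibers determines a matrix $S$ by
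\[
\nabla u_a=\sum_{b=1}^sS_{ab}e_b .
\]
For the \emph{Gram--Schmidt frame} used in \cite{Hirsch}, $S$ is lower triangular with positive diagonal. The \emph{polar frame} is the one for which $S$ is symmetric and positive definite.

\begin{theorem}\label{thm formula}
Let $u$ be a $C^3$ submersion, $1\le s\le n-1$, and let $e_a$ be its Gram--Schmidt frame or its polar frame. For a positive $C^2$ function $\rho$ put $\sigma=\rho/J$ and $d_a=\rho^{-1}\dv(\rho e_a)$. Then
\begin{equation}\label{formula}
\begin{split}
2\rho^{-1}\Delta\rho-2\Delta_\Sigma\log\sigma
={}&\scal-\scal_\Sigma+|\nabla\log\rho|^2+|\nS\log\sigma|^2\\
&+\sum_a\bigl(2e_a(d_a)+d_a^2\bigr)+Q,
\end{split}
\end{equation}
where $Q\ge\frac1{n-1}\sum_a(\dv e_a)^2+\frac1s|\nS\log J|^2$. In particular, at a point where all $d_a$ vanish,
\begin{equation}\label{sharp}
2\rho^{-1}\Delta\rho-2\Delta_\Sigma\log\sigma\ge\scal-\scal_\Sigma+\kappa|\nabla\log\rho|^2+2\sum_ae_a(d_a).
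\end{equation}
Here $\kappa=\frac n{n-1}$ if $s\le n-2$ or $\nS\sigma=0$, and $\kappa=\frac{n+1}n$ otherwise. Both values are optimal.
\end{theorem}

In the notation of \cite{Hirsch} we have $\rho=|Z_0|$, $\sigma=|Z_s|$ and $d_{m+1}=|Z_m|^{-1}\dv_{\Sigma_m}Z_m$. Thus \cite[Theorem 1.1]{Hirsch} is \eqref{sharp} for the Gram--Schmidt frame and $s=n-1$, with $1$ in place of $\kappa$.

To use the formula globally one has to solve
\begin{equation}\label{system}
\dv(\rho e_a)=0\quad(1\le a\le s),\qquad d(\sigma\,du_1\wedge\dots\wedge du_s)=0 .
\end{equation}
The last equation says that $\nS\sigma=0$, and it removes the second Laplacian. Hirsch imposes $\sigma=1$. For his frame this is locally equivalent, because a function of $u$ can be absorbed into $du_s$ without changing the frame.

A smooth submersion from a closed manifold to $T^s=\R^s/\mathbb Z^s$ is a fiber bundle, so in general solutions must degenerate. Our main result constructs such solutions in the two cases that concern scalar curvature. We write $|A|_*=\tr(AA^T)^{1/2}$ for the trace norm.

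\begin{theorem}\label{thm existence}
Let $(M^n,g)$ be closed and connected, $n\ge3$, and let $s\in\{n-1,n-2\}$. Let $\bar u:M\to T^s$ be smooth, put $\alpha=d\bar u$, and assume that $\alpha_1\wedge\dots\wedge\alpha_s$ is not exact.

Then there are a nonzero function $0\le\rho\in W^{1,2}\cap L^\infty$ and a map $u:\Omega=\{\rho>0\}\to T^s$ with $\rho\exp(2\pi\mathbf iu_a)\in BV(M)$, whose approximate differential $du$ has rank $s$ almost everywhere on $\Omega$. Its polar frame has the following properties, where multiples of $\rho$ are extended by zero and derivatives are distributional on all of $M$.
\begin{enumerate}
\item[(i)] $\dv(\rho e_a)=0$ for $1\le a\le s$.
\item[(ii)] The form $\omega=\rho\,e_1^\flat\wedge\dots\wedge e_s^\flat=\sigma\,du_1\wedge\dots\wedge du_s$ is closed and cohomologous to $\alpha_1\wedge\dots\wedge\alpha_s$. Moreover $0<\sigma\le1$ on $\Omega$.
\item[(iii)] There are smooth maps $v^j\simeq\bar u$ with $(v^j,dv^j)\to(u,du)$ almost everywhere on $\Omega$ and
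\[
\lim_{j\to\infty}\int_M\rho|dv^j|_*=\inf_{v\simeq\bar u}\int_M\rho|dv|_*=\sum_a\int_M\rho\,\alpha_a(e_a).
\]
\item[(iv)] With $|\nabla\rho|^2/\rho=0$ outside $\Omega$, we have on $M$
\begin{align*}
2\Delta\rho&\ge\scal\rho+\frac n{n-1}\frac{|\nabla\rho|^2}\rho&&\text{if }s=n-1,\\
2\Delta\rho&\ge\bigl(\scal-2\sec(\ker du)\bigr)\rho+\frac{|\nabla\rho|^2}\rho&&\text{if }s=n-2.
\end{align*}
\end{enumerate}
\end{theorem}

The polar frame helps because it is the gradient of the convex function $|\cdot|_*$. It therefore obeys a Bochner formula for Ricci curvature in addition to \eqref{formula}. After integration, each of the two formulas has a term without sign, namely $\langle\nabla|du|_*,\nabla\rho\rangle$ and $\langle\nabla J,\nabla\rho\rangle$. If $\rho$ is roughly $J+\eta|du|_*$, these terms combine to a square. This gives a $W^{2,2}$ estimate in every dimension, and at the end we let $\eta\to0$.

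\subsection{Minimal slicings}

By (iii), $u$ minimizes a single convex functional and is calibrated by the fields $\rho e_a$. This takes the place of the successive minimizations in a weighted slicing. The Gram--Schmidt frame reappears when the components of $u$ have very different scales, so Hirsch's own system can be solved up to an arbitrarily small error.

\begin{corollary}\label{cor slicing}
For $N\in\mathbb N$ apply Theorem \ref{thm existence} to the map with components $N^{s-a}\bar u_a$. Put $\hat\rho=N^{-s(s-1)/2}\rho$, and let $\nu_a$ be the Gram--Schmidt frame of the solution. As $N\to\infty$, the functions $\hat\rho$ stay bounded in $W^{1,2}\cap L^\infty$ and away from zero in $L^1$, and $\hat\rho(\nu_a-e_a)\to0$ in $L^q$ for all $q<\infty$. Hence $\dv(\hat\rho\nu_a)\to0$ in $W^{-1,q}$.
\end{corollary}

\subsection{Spinors and the Lichnerowicz inequality}

In dimension three, a harmonic spinor $\psi$ yields three orthogonal divergence-free vector fields of length $|\psi|^2$; see \cite{Nester, DMH, Hirsch}. We obtain such fields in all dimensions, without a spin structure. The constant $\frac n{n-1}$ is that of the refined Kato inequality for harmonic spinors, cf.\ \cite{Hijazi}.

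\begin{corollary}\label{cor spinors}
Let $(M^n,g)$, $n\ge3$, be closed, connected and oriented, with $n-1$ classes in $H^1(M;\mathbb Z)$ whose cup product is nonzero over $\R$. Then $M$ carries $n$ pairwise orthogonal, bounded, weakly divergence-free vector fields of a common length $\rho\not\equiv0$ with
\[
2\Delta\rho\ge\scal\rho+\frac n{n-1}\frac{|\nabla\rho|^2}{\rho}.
\]
In particular, $\scal\ge0$ implies $\scal\equiv0$.
\end{corollary}

The last assertion contains the Geroch conjecture for manifolds such as $T^n\#X$. That obstruction is known, by \cite{SY79} for $n\le7$, by \cite{GL} for spin manifolds, and by descent through singular hypersurfaces in general \cite{SY22, BZ}; see also \cite{BW}. The proof given here uses neither minimal hypersurfaces nor index theory.

\subsection{Level sets}

For $s=n-2$, \eqref{system} is the polar version of the system that Hirsch proposed for extending Stern's identity. The curvature term in (iv) is twice the $(n-2)$-intermediate curvature of \cite{BHJ}.

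Three questions remain open. We do not prove that the fibers of a weak solution are regular enough for the Gauss--Bonnet theorem, which is why (iv) involves the ambient sectional curvature. We do not know whether $\sigma\equiv1$. Finally, for the Gram--Schmidt frame we obtain only the approximate solutions of Corollary \ref{cor slicing}.

\section{Proof of the sharp Bochner formula}

For a local orthonormal frame $e_1,\dots,e_n$ write $\Gamma_{ijk}=\langle\nabla_{e_i}e_j,e_k\rangle$ and $\delta_k=\dv e_k=\sum_i\Gamma_{iki}$. For $i<j<k$ put
\[
q_{ijk}=x^2+y^2+z^2-(x+y+z)^2,\qquad(x,y,z)=(\Gamma_{ijk},\Gamma_{jki},\Gamma_{kij}).
\]
The first lemma is a weighted form of the classical expression for scalar curvature in a moving frame, cf.\ \cite{CLZ}.

\begin{lemma}\label{lem frame}
For a function $\phi$ and $d_k=\delta_k+e_k(\phi)$ we have
\[
2\Delta\phi+|\nabla\phi|^2=\scal+\sum_k\bigl(2e_k(d_k)+d_k^2\bigr)+\sum_{i,k}\Gamma_{iki}^2+\sum_{i<j<k}q_{ijk}.
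\]
\end{lemma}

\begin{proof}
Sum $\Ric(X,X)=\dv(\nabla_XX)-X(\dv X)-\tr(\nabla X\circ\nabla X)$ over $X=e_k$. Since $\sum_k\nabla_{e_k}e_k=-\sum_k\delta_ke_k$, this gives
\[
\scal=-\sum_k\bigl(2e_k(\delta_k)+\delta_k^2\bigr)-\sum_{i,j,k}\Gamma_{ikj}\Gamma_{jki}.
\]
In the last sum, the terms with $i=j$ give $\sum\Gamma_{iki}^2$, each set of three distinct indices gives $-2(xy+yz+zx)=q_{ijk}$, and the other terms vanish. Now use $\Delta\phi=\sum_k(e_ke_k\phi+\delta_ke_k\phi)$.
\end{proof}

Complete the frame of Theorem \ref{thm formula} by fields $e_{s+1},\dots,e_n$ tangent to the fibers. A constant rotation of the target rotates the polar frame and preserves all terms of \eqref{formula} other than $Q$. So in the polar case we may assume that $S=\operatorname{diag}(\lambda_1,\dots,\lambda_s)$ at the point $p$ under consideration. The algebra in the next lemma is the same as for left-invariant metrics in dimension three \cite{Milnor}.

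\begin{lemma}\label{lem sign}
For both frames, $q_{ijk}\ge0$ at $p$ whenever $i<j<k$ and $i\le s$.
\end{lemma}

\begin{proof}
Let $\theta^i$ be the dual coframe. Then
\[
d\theta^i(e_j,e_k)=-(y+z),\quad d\theta^j(e_k,e_i)=-(z+x),\quad d\theta^k(e_i,e_j)=-(x+y).
\]
For the Gram--Schmidt frame, $e_j$ and $e_k$ are tangent to the level sets of $(u_1,\dots,u_i)$, and $e_i$ is normal to them. Hence $y+z=0$ and $q_{ijk}=y^2+z^2$.

For the polar frame, the symmetry of $S$ means that $\sum_adu_a\wedge\theta^a=0$. Differentiating gives $\sum_a\lambda_a\theta^a\wedge d\theta^a=0$ at $p$. Set $\lambda_l=0$ for $l>s$ and evaluate on $(e_i,e_j,e_k)$. We obtain
\[
x+y+z=\frac{\lambda_ix+\lambda_jy+\lambda_kz}{\lambda_i+\lambda_j+\lambda_k}.
\]
This is a convex combination, so $(x+y+z)^2\le\max(x^2,y^2,z^2)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm formula}]
By the coarea formula, every field $X$ tangent to the fibers satisfies
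\begin{equation}\label{coarea}
\dv(JX)=J\dv_\Sigma X .
\end{equation}
For $k>s$ it follows that $\rho^{-1}\dv(\rho e_k)=\sigma^{-1}\dv_\Sigma(\sigma e_k)$ and $e_k(\log J)=-\sum_{a\le s}\Gamma_{aka}$. Apply Lemma \ref{lem frame} to $\log\rho$ on $M$ and to $\log\sigma$ on $\Sigma$, and subtract. The terms in which all indices exceed $s$ cancel. What remains is \eqref{formula}, where $Q$ is the sum of those $\Gamma_{iki}^2$ and $q_{ijk}$ that have an index at most $s$. Lemma \ref{lem sign} and the Cauchy--Schwarz inequality give
\begin{equation}\label{Q}
Q\ge\sum_{a\le s}\sum_{i\ne a}\Gamma_{iai}^2+\frac1s|\nS\log J|^2,
\end{equation}
and $\sum_{i\neq a}\Gamma_{iai}^2\ge\delta_a^2/(n-1)$. If $d_a=0$, then $\delta_a=-e_a(\log\rho)$. Together with
\[
|\nS\log\sigma|^2+\frac1s|\nS\log J|^2\ge\frac1{s+1}|\nS\log\rho|^2,
\]
where $\frac1{s+1}$ improves to $\frac1s$ if $\nS\sigma=0$, this proves \eqref{sharp}.

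For optimality take $g=\exp(2w)g_{\R^n}$ and $u_a=x_a$. Both frames are $\exp(-w)\partial_a$, and all $q_{ijk}$ vanish. Choose $w=x_1$ and $\log\rho=-(n-1)w$, or, if $s=n-1$, choose $w=x_n$ and $\log\rho=-nw$. In both cases $d_a\equiv0$ and $Q=(n-1)|\nabla w|^2$. Equality holds in \eqref{sharp} with $\kappa=\frac n{n-1}$ and $\nS\sigma=0$ in the first case, and with $\kappa=\frac{n+1}n$ in the second.
\end{proof}

\section{The regularized system}

From now on we are in the setting of Theorem \ref{thm existence}. We may assume that $\alpha$ is harmonic, and we consider maps $u=\bar u+f$ with $f:M\to\R^s$. Let $\eps,\eta\in(0,1]$. Constants $C$ depend only on $(M,g)$ and $\alpha$. Repeated indices $a$ in inner products are summed. We put $c=\frac n{n-1}$ if $s=n-1$, and $c=1$ if $s=n-2$.

For $A\in\operatorname{Hom}(TM,\R^s)$ we redefine
\[
S=(AA^T+\eps^2)^{1/2},\qquad J=\det S,\qquad F=\tr S,\qquad E=S^{-1}A=DF(A).
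\]
These are smooth in $A$ and commute with parallel transport. We usually evaluate them at $A=du$.

As in elliptic regularization \cite{HI}, they come from extra dimensions. (Graphs are also used to deform scalar curvature in \cite{OAI, MWXYZ}.) The map $U(x,z)=u(x)+\eps z$ is a submersion on $M\times\R^s$. In this section $e_a$ is its polar frame, $\delta_a=\dv e_a$, and $\Sigma$ denotes its $n$-dimensional fibers, with second fundamental form $\mathrm{II}$ and mean curvature vector $H$. The matrix and the Jacobian of $U$ are $S$ and $J$, and the component of $e_a$ along $M$ is the row $E_a$ of $E$. Nothing depends on $z$, and all integrals are taken over $M$.

At a given point, rotate the target so that $\nabla u_a=\mu_av_a$ for an orthonormal basis $v_1,\dots,v_n$. Put $\lambda_a=(\mu_a^2+\eps^2)^{1/2}$. Then $e_a=(\mu_av_a+\eps\partial_{z_a})/\lambda_a$, and
\[
\tau_b=(\eps v_b-\mu_b\partial_{z_b})/\lambda_b\quad(b\le s),\qquad\tau_i=v_i\quad(s<i\le n)
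\]
is an orthonormal basis of $T\Sigma$. With $Q$ as in \eqref{formula} for $U$, set
\begin{gather*}
\cR=\scal-\sum_{i\ne j}\sec(\tau_i,\tau_j),\qquad \cD=\langle\nabla E_a,\nabla^2u_a\rangle,\\
B=\sum_a\delta_a^2+|\nS\log J|^2+Q+|\mathrm{II}|^2-|H|^2 .
\end{gather*}

\begin{lemma}\label{lem algebra}
We have $\cD=\sum_a\lambda_a|\nabla e_a|^2$, $D^2F\ge\eps^2F^{-3}$ and $|\nS F|^2\le F\cD$. With $\cK=(1+F)^{s-1}\cD/J$ we also have $|\nS\log J|^2\le C\cK$ and
\begin{equation}\label{B}
B\ge c\,\mathbf 1_{\{\min\lambda_a\ge\sqrt\eps\}}\sum_a\delta_a^2+c\,|\nS\log J|^2-C\eps^{1/4}\cK .
\end{equation}
\end{lemma}

\begin{proof}
Differentiate $\nabla U_a=\sum_bS_{ab}e_b$ along a variation $\dot A$. Since $\dot S$ is symmetric and $\langle\dot e_a,e_b\rangle$ is skew,
\[
D^2F(\dot A,\dot A)=\langle\dot e_a,\dot A_a\rangle=\sum_a\lambda_a|\dot e_a|^2\ge\sum_{a,i}\lambda_a^{-1}\dot A_a(\tau_i)^2\ge\eps^2F^{-3}|\dot A|^2 .
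\]
This proves the first two claims. The third follows from
\[
\tau_i(F)=\sum_a\nabla^2U_a(\tau_i,e_a)=\sum_a\lambda_a\langle\nabla_{e_a}e_a,\tau_i\rangle .
\]
Also $|\nabla e_a|^2\le\cD/\lambda_a\le\cK$, which bounds $\tau_i(\log J)=\sum_a\langle\nabla_{e_a}e_a,\tau_i\rangle$.

Fix $a$, and put $h_i=\langle\nabla_{\tau_i}e_a,\tau_i\rangle$, $y_b=\langle\nabla_{e_b}e_a,e_b\rangle$ and $H_a=\sum_ih_i$. Then $\delta_a=H_a+\sum_{b\ne a}y_b$. By \eqref{Q} and $1+\frac1s\ge c$,
\[
B\ge c|\nS\log J|^2+\sum_aB_a,\qquad B_a=\delta_a^2+\sum_{b\ne a}y_b^2+2\sum_ih_i^2-H_a^2 .
\]

Suppose that $\lambda_a<\sqrt\eps$. For $b\neq a$ we have $J/\lambda_b\le\lambda_aF^{s-2}$, so $y_b^2\le|\nabla e_b|^2\le\cD/\lambda_b\le\sqrt\eps\,\cK$. Thus $B_a\ge\delta_a^2-H_a^2\ge-C\eps^{1/4}\cK$.

Suppose that $\lambda_a\ge\sqrt\eps$. Since $e_a$ is independent of $z$, for $b\le s$ we have
\[
h_b^2\le\frac{\eps^2}{\lambda_b^2}\frac{\cD}{\lambda_a}\le\eps\cK .
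\]
Here we used $\lambda_b\ge\eps$ and $J\le\lambda_a\lambda_bF^{s-2}$ if $b\ne a$, and $\lambda_a^2\ge\eps$ if $b=a$. So $H_a=\sum_{i>s}h_i+O(\sqrt{\eps\cK})$. If $s=n-2$, this sum has two terms, and $B_a\ge\delta_a^2-C\sqrt\eps\,\cK$. If $s=n-1$, then
\[
B_a\ge\delta_a^2+\sum_{b\ne a}y_b^2+h_n^2-C\sqrt\eps\,\cK\ge\Bigl(1+\frac1s\Bigr)\delta_a^2-C\sqrt\eps\,\cK.\qedhere
\]
\end{proof}

\begin{lemma}\label{lem integral}
Let $u$, the functions $\rho>0$, $\zeta$, $\xi$ and the vector fields $Y_a$ be smooth on $M$. Put $\Xi=\rho\nS J-J\nS\rho$. Then
\begin{align}
\sum_a\int\dv(\rho E_a)\dv(\zeta JE_a)&=\int\langle\nabla(\zeta J),\nabla\rho\rangle+\langle\nabla\zeta,\Xi\rangle+\tfrac12\zeta\rho J(\cR+B),\label{I}\\
\sum_a\int\dv Y_a\,\dv(\xi\nabla u_a)&=\int\xi\langle\nabla Y_a,\nabla^2u_a\rangle+\xi\Ric(Y_a,\nabla u_a)+\langle\nabla\xi,\nabla_{\nabla u_a}Y_a\rangle.\label{II}
\end{align}
If $Y=\rho E$, then $\langle\nabla Y_a,\nabla^2u_a\rangle=\langle\nabla F,\nabla\rho\rangle+\rho\cD$.
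\end{lemma}

\begin{proof}
Put $w=\zeta J$, $\phi=\log\rho$ and $\psi=\log(\rho/J)$. Integration by parts, using \eqref{coarea} in the second line, gives
\begin{align*}
\int w\rho\,(2\Delta\phi+|\nabla\phi|^2)&=-\int2\langle\nabla w,\nabla\rho\rangle+w\rho|\nabla\phi|^2,\\
\int w\rho\,(2\Delta_\Sigma\psi+|\nS\psi|^2)&=\int2\langle\nabla\zeta,\Xi\rangle+w\rho\bigl(|\nS\log J|^2-|\nS\phi|^2\bigr),\\
\int w\rho\,(2e_a(d_a)+d_a^2)&=\int w\rho\bigl(\delta_a^2-e_a(\phi)^2\bigr)-2\dv(\rho e_a)\dv(we_a).
\end{align*}
Multiply \eqref{formula} for $U$ by $w\rho$, integrate, and insert these three lines. With the Gauss equation $\scal-\scal_\Sigma=\cR+|\mathrm{II}|^2-|H|^2$ we obtain \eqref{I}. Equation \eqref{II} is a case of the Bochner identity $\int\dv X\dv Z=\int\tr(\nabla X\circ\nabla Z)+\Ric(X,Z)$. The last claim follows from $E=DF$.
\end{proof}

We will use these identities for $u\in W^{2,2}$, with $\rho,\zeta,\xi,Y$ smooth functions of $(x,du)$ and derivatives given by the chain rule. In each use $\zeta$ has compact support in $du$, and either so does $\xi$, or $\xi=1$ and $DY$ is bounded. Both sides are then continuous on $W^{2,2}$, so the identities extend by density.

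We now choose the relation between $\rho$ and $du$. Let
\[
t(r)=(1+r)^{\frac1n-1},\qquad\beta(r)=r\,t(r).
\]
Then $t/n\le\beta'\le t$, $r|t'|\le t$ and $\beta(r)\le r^{1/n}$. Fix a smooth nonincreasing $\chi$ with $\chi=1$ on $[0,1]$ and $\chi=0$ on $[2,\infty)$. Put $t_j(r)=t(r)\chi(r/j)$ and $t_\infty=t$. For $\theta\in[0,1]$ and $1\le j\le\infty$ define $\rho=\rho(A)$ and $\zeta=\zeta(A)$ by
\begin{equation}\label{closure}
\beta(\rho)=\zeta J+\eta F,\qquad\zeta=\theta\,t_j(\rho).
\end{equation}
The function $\beta-\theta Jt_j$ has positive derivative, is nonpositive at $0$, and is unbounded. So $\rho$ is well defined, positive, and smooth in $(\theta,A)$. From \eqref{closure} we get $\eta F\le\rho^{1/n}$ and $\rho\le F^s+F(1+\rho)^{1-1/n}$. Hence
\begin{equation}\label{growth}
(\eta F)^n\le\rho\le C(1+F)^n,\qquad t(\rho)(1+F)^{s-1}\le C_\eta(1+\rho)^{-1/n}.
\end{equation}
Define
\[
\cE=t(\rho)|\nabla\rho|^2+\eta\rho\cD,\qquad
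\cQ=\beta'(\rho)|\nabla\rho|^2+\langle\nabla\zeta,\Xi\rangle+\tfrac12\zeta\rho JB+\eta\rho\cD .
\]

\begin{lemma}\label{lem coercive}
If $\eps\le\eps_0(\eta)$ and $j_0(\eta)\le j\le\infty$, then $\cQ\ge\cE/n$ for all $\theta\in[0,1]$.
\end{lemma}

\begin{proof}
Since $t_j'\le0$,
\[
\langle\nabla\zeta,\Xi\rangle=\theta|t_j'|J\bigl(|\nS\rho|^2-\rho\langle\nS\rho,\nS\log J\rangle\bigr)\ge-\tfrac14\theta|t_j'|\rho^2J|\nS\log J|^2 .
\]
Moreover $\theta\rho|t_j'|\le\zeta+Ct(\rho)\mathbf 1_{\{\rho\ge j\}}$. Lemma \ref{lem algebra} and \eqref{growth} therefore give
\[
\langle\nabla\zeta,\Xi\rangle+\tfrac12\zeta\rho JB\ge-C\bigl(\eps^{1/4}+\mathbf 1_{\{\rho\ge j\}}\bigr)t(\rho)\rho J\cK\ge-C_\eta\bigl(\eps^{1/4}+j^{-1/n}\bigr)\rho\cD .
\]
Choose $\eps_0$ and $j_0$ so that the right-hand side is at least $-\frac\eta2\rho\cD$.
\end{proof}

\begin{proposition}\label{prop approx}
Let $\eps\le\eps_0(\eta)$, $\theta=1$ and $j=\infty$, so that $\rho=J+\eta F/t(\rho)$. There is $u=\bar u+f\in W^{2,2}\cap W^{1,n+1}$ such that $\dv(\rho E_a)=0$, both almost everywhere and in distributions, and
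\begin{equation}\label{bounds}
\int\rho F+\cE\le C .
\end{equation}
\end{proposition}

\begin{proof}
\emph{Step 1: truncation.} First let $j\ge j_0$ be finite and $\theta\in[0,1]$. Take $L>\max(j,\beta(2j)/\eta)$. Since $F\ge|A|$, near $\{|A|\ge L\}$ we have $\zeta=0$ and $\rho=h(F)$, where $h(r)=\beta^{-1}(\eta r)$. Let $\tilde h$ be smooth, nondecreasing and eventually constant, with $\tilde h(F)=h(F)$ for $|A|\le2L$. Let $\Theta$ be a smooth convex radial function which vanishes for $|A|\le1$ and has $D\Theta(A)=A$ for $|A|\ge2$. Define the smooth map
\[
Y^\theta(A)=\begin{cases}\rho E,&|A|\le L,\\ \tilde h(F)E+L\,D\Theta(A/L),&|A|\ge L.\end{cases}
\]
Its derivative is bounded, and it is independent of $\theta$ for $|A|\ge L$. Lemma \ref{lem algebra} and \eqref{growth} give $\rho D^2F\ge c_0:=\eta^n\eps^{n-1}$. Hence $DY^\theta\ge c_0$ for $|A|\ge L$, and $DY^0\ge c_0$ everywhere. Finally, $Y^\theta(A)$ arises from $A$ by applying a nonnegative nondecreasing function to its singular values, so
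\begin{equation}\label{aligned}
|Y^\theta(A)|\,|A|\le s\,\langle Y^\theta(A),A\rangle .
\end{equation}

\emph{Step 2: the a priori estimate.} Let $f\in W^{2,2}$ have mean zero, and put $Y=Y^\theta(du)$ and $\cA_\theta f=(\dv Y_a)_a$. Add \eqref{I} and $\eta$ times \eqref{II} with $\xi=1$. By \eqref{closure},
\[
\langle\nabla(\zeta J),\nabla\rho\rangle+\eta\langle\nabla F,\nabla\rho\rangle=\beta'(\rho)|\nabla\rho|^2 .
\]
The Ricci term is bounded by \eqref{aligned}. Since $\langle E,A\rangle\ge F-s$, \eqref{growth} shows that for $|A|\le L$
\begin{equation}\label{lower order}
\zeta\rho J\le\rho^{1+1/n}\le C\rho(1+F)\le C(1+\langle Y,A\rangle),
\end{equation}
which bounds the term containing $\cR$. Lemma \ref{lem coercive} now gives
\begin{multline}\label{apriori}
\frac1n\int_{\{|du|\le L\}}\cE+\eta c_0\int_{\{|du|>L\}}|\nabla^2u|^2\\
\le\sum_a\int\dv Y_a\,\dv(\zeta JE_a+\eta\nabla u_a)+C\int\bigl(1+\langle Y,du\rangle\bigr).
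\end{multline}
Note that $\cE\ge\eta c_0|\nabla^2u|^2$. With constants depending on $\eps,\eta,j$, the second divergence is $O(|\nabla^2u|)$ and $1+\langle Y,A\rangle$ is comparable to $1+|A|^2$. Testing $\cA_\theta f$ with $f$ thus bounds $\|du\|_{L^2}$ by a multiple of $1+\|\cA_\theta f\|_{L^2}$. We conclude that
\[
\|f\|_{W^{2,2}}\le C_0(1+\|\cA_\theta f\|_{L^2}).
\]
By Step 1 we also have
\[
\|\cA_\theta f-\cA_{\theta'}f\|_{L^2}\le C_1|\theta-\theta'|(1+\|f\|_{W^{2,2}}).
\]
Here $C_0$ and $C_1$ are independent of $f$, $\theta$ and $\theta'$.

\emph{Step 3: continuation.} We use a variant of Campanato's method of near operators \cite{Campanato}. All functions in this step have mean zero. Call $\theta$ \emph{good} if $\cA_\theta f=K(f)$ has a solution in $W^{2,2}$ for every continuous map $K$ from $W^{1,2}$ into a bounded subset of a finite-dimensional space of smooth functions.

The operator $\cA_0$ comes from a uniformly convex functional with bounded Hessian. So it is a homeomorphism $W^{1,2}\to W^{-1,2}$, and difference quotients show that $\cA_0^{-1}(L^2)\subset W^{2,2}$. Brouwer's theorem for $K\circ\cA_0^{-1}$ shows that $0$ is good.

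Let $\theta$ be good, let $C_0C_1|\theta-\theta'|\le\frac12$, and let $K$ be given. Let $\Pi_l$ be the $L^2$ projection onto the first $l$ eigenfunctions of $\Delta$. As $Y^\theta-Y^{\theta'}$ is bounded and Lipschitz, $\Pi_l(\cA_\theta-\cA_{\theta'})$ is a map of the same kind as $K$. Hence we can solve
\[
\cA_\theta f^l=K(f^l)+\Pi_l(\cA_\theta f^l-\cA_{\theta'}f^l).
\]
By Step 2, the $f^l$ are bounded in $W^{2,2}$. A subsequence converges in $W^{1,2}$, and testing with eigenfunctions shows that the limit solves $\cA_{\theta'}f=K(f)$. So $\theta'$ is good. After finitely many steps we find that $1$ is good, and we obtain a solution of $\cA_1f=0$.

\emph{Step 4: the limit $j\to\infty$.} This solution satisfies $\int\langle Y,du\rangle=\int\langle Y,\alpha\rangle$. By \eqref{aligned}, $\langle Y,\alpha\rangle\le\frac12\langle Y,du\rangle$ where $|du|\ge2s\max|\alpha|$. Elsewhere $|Y|\le C$ by \eqref{growth}, if $j$ is large. So $\int\langle Y,du\rangle\le C$.

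By \eqref{apriori}, the solutions are bounded in $W^{2,2}$ independently of $j$. Along a subsequence they converge weakly in $W^{2,2}$, and their differentials converge almost everywhere. On any bounded set of matrices the truncation is inactive for large $j$. Thus the equation holds almost everywhere in the limit. It also holds in distributions, since \eqref{aligned} makes the fields $Y$ equi-integrable. Lower semicontinuity, \eqref{apriori} and \eqref{lower order} give \eqref{bounds}. Finally $F^{n+1}\le\eta^{-n}\rho F$, so $u\in W^{1,n+1}$.
\end{proof}

\section{Proof of the existence theorem}

Choose $\eta_k\to0$ and $\eps_k\le\min(\eta_k,\eps_0(\eta_k))$. Let $u^k=\bar u+f^k$ be given by Proposition \ref{prop approx}, and mark the associated quantities with $k$. We pass to subsequences without comment.

Put $p=1+\frac1n$. By \eqref{growth} and \eqref{bounds}, $\rho_k$ is bounded in $L^p$. By H\"older's inequality,
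\[
\int|\nabla\rho_k|^p\le\Bigl(\int t(\rho_k)|\nabla\rho_k|^2\Bigr)^{p/2}\Bigl(\int(1+\rho_k)^p\Bigr)^{1-p/2}\le C .
\]
So $\rho_k\to\rho$ weakly in $W^{1,p}$, strongly in $L^p$, and almost everywhere. Let $\Omega=\{\rho>0\}$, and let $E$ and $\cR$ now denote the weak-$*$ limits of $E^k$ and $\cR_k$ in $L^\infty$. Then $E$ has operator norm at most one, and $\dv(\rho E_a)=0$. Since $0\le|A|_*-\langle E(A),A\rangle\le s\eps$, testing the equation with $f^k$ gives
\[
m:=\int\rho\langle E,\alpha\rangle=\lim_{k\to\infty}\int\rho_k|du^k|_* .
\]
The functions $\rho_k\exp(2\pi\mathbf iu^k_a)$ are bounded in $W^{1,1}$. Hence $u^k\to u$ almost everywhere on $\Omega$, where $\rho\exp(2\pi\mathbf iu_a)\in BV$. In particular, $u$ is approximately differentiable almost everywhere on $\Omega$.

By \eqref{bounds}, $F_k$ is bounded in measure on $\Omega$. So $J_k=\rho_k-\eta_kF_k/t(\rho_k)\to\rho$ in measure there. Since $\min\lambda_a\ge J/F^{s-1}$, we obtain:
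\begin{itemize}
\item[($\ast$)] For every $\gamma>0$ there is a compact subset of $(0,\infty)$ which, for large $k$, contains $\rho_k$ and the singular values of $du^k$ on all of $\Omega$ except a set of measure $\gamma$. Moreover, $|du^k_1\wedge\dots\wedge du^k_s|\to\rho$ in measure on $\Omega$.
\end{itemize}

\begin{lemma}\label{lem limit}
We have $\rho\in W^{1,2}\cap L^\infty$ and $2\Delta\rho\ge\cR\rho+c|\nabla\rho|^2/\rho$ on $M$.
\end{lemma}

\begin{proof}
We first work with fixed $k$ and omit the index. Let $\varphi\ge0$ be smooth and $\xi=\varphi\,\chi(\rho/\ell)$. Add \eqref{I} with weight $\xi t(\rho)$ and $\eta$ times \eqref{II} with $Y=\rho E$. This gives
\begin{equation}\label{local}
\int\xi\cQ+\langle\nabla\xi,\beta(\rho)\nabla\rho+V\rangle+\tfrac12\xi\beta(\rho)J\cR+\eta\xi\Ric(Y_a,\nabla u_a)=0,
\end{equation}
where $V=t\Xi-\eta F\nabla\rho+\eta\sum_a\nabla_{\nabla u_a}Y_a$. Differentiating \eqref{closure} yields
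\[
t\,\Xi=\beta'(\rho)(\rho-J)\nS\rho-\eta\rho\nS F .
\]
Since $\eta F=t\,(\rho-J)\le t\rho$, Lemma \ref{lem algebra} implies
\begin{equation}\label{V}
|t\,\Xi|+|V|\le C\eta\bigl(F|\nabla\rho|+\rho\sqrt{F\cD}\bigr)\le C\sqrt{\eta\rho F\cE}.
\end{equation}
In particular $(\beta|\nabla\rho|+|V|)|\nabla\rho|/\rho\le C\cE$. So the terms containing $\chi'$ tend to zero as $\ell\to\infty$, and \eqref{local} holds with $\xi=\varphi$. By \eqref{bounds}, the terms containing $V$ and $\Ric$ are then $O(\sqrt\eta)$.

Let $O_k\subset\Omega$ be the set where $\min\lambda_a\ge\sqrt\eps$ and $\eta F\le\sqrt\eta\,tJ$. By ($\ast$), $|\Omega\setminus O_k|\to0$. On $O_k$ we have $J\le\rho\le(1+\sqrt\eta)J$, and \eqref{V} gives
\[
|\langle\nabla t(\rho),\Xi\rangle|\le C\eta^{1/4}\cE,\qquad t\rho J\,|\nS\log J-\nS\log\rho|^2=\frac{|t\,\Xi|^2}{t\rho J}\le C\sqrt\eta\,\cE .
\]
The equation says that $\delta_a=-e_a(\log\rho)$. By \eqref{B} and the choice of $\eps_0$, it follows that
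\[
\cQ\ge\bigl(\beta'+\tfrac c2t\bigr)|\nabla\rho|^2-C\eta^{1/4}\cE\quad\text{on }O_k .
\]
Elsewhere $\cQ\ge0$.

Now let $k\to\infty$. The functions $\mathbf 1_{O_k}(\beta'+\frac c2t)^{1/2}(\rho_k)$ are bounded and converge in measure. So their products with $\nabla\rho_k$ converge weakly, and lower semicontinuity applies. Recall also that $\nabla\rho=0$ almost everywhere outside $\Omega$. Put $w(r)=\int_0^r\beta$. Then $w(\rho_k)\to w(\rho)$ and $\beta(\rho_k)J_k\to\beta(\rho)\rho$ in $L^1$, as both are dominated by $\rho_k^p$. We obtain
\begin{equation}\label{weighted}
\int\varphi\bigl(\beta'(\rho)+\tfrac c2t(\rho)\bigr)|\nabla\rho|^2+\beta(\rho)\langle\nabla\varphi,\nabla\rho\rangle+\tfrac12\varphi\beta(\rho)\rho\cR\le0 .
\end{equation}
Since $r\beta(r)\le2w(r)$, this implies $\Delta w(\rho)\ge-Cw(\rho)$. So $\rho$ is bounded by the mean value inequality, and $\varphi=1$ shows that $\rho\in W^{1,2}$.

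Thus \eqref{weighted} extends to $0\le\varphi\in W^{1,2}\cap L^\infty$. Replace $\varphi$ by $\varphi/(\beta(\rho)+\gamma)$, and put $b=\beta(\rho)/(\beta(\rho)+\gamma)$. Since $\langle\nabla b,\nabla\rho\rangle\ge0$, we get
\[
\int b\,\Bigl(2\langle\nabla\varphi,\nabla\rho\rangle+\varphi\cR\rho+c\varphi\frac{|\nabla\rho|^2}\rho\Bigr)\le0 .
\]
As $\gamma\downarrow0$ we have $b\uparrow\mathbf 1_\Omega$, and the lemma follows.
\end{proof}

It remains to identify $E$ with the polar frame of $u$. The lifts $f^k$ need not be bounded. We repair this by piecewise integer translations, in the spirit of \cite{Friedrich}.

\begin{lemma}\label{lem lifts}
For every $\delta>0$ there is a bounded sequence $\tilde f^k$ in $W^{1,1}\cap L^\infty$ such that $\tilde u^k=\bar u+\tilde f^k$ satisfies
\[
\limsup_{k\to\infty}\int_{\{\tilde u^k\ne u^k\}}\rho_k\le\delta,\qquad\limsup_{k\to\infty}\int\rho_k|d\tilde u^k|_*\le m+\delta .
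\]
\end{lemma}

\begin{proof}
Fix $k$, $a$ and $\gamma>0$. For $l\in\mathbb Z$ let $\chi_l=(1-\operatorname{dist}(\cdot,[l,l+1]))_+$ and $b_l=\|\rho_k\chi_l(f^k_a)\|_{W^{1,1}}$. Then $\sum_lb_l\le C$. Let $I$ be the union of the intervals $[l,l+1]$ with $b_l>\gamma$. There are at most $C/\gamma$ of them, and the Sobolev inequality gives
\[
\int_{\{f^k_a\notin I\}}\rho_k^{\frac n{n-1}}\le C\sum_{b_l\le\gamma}b_l^{\frac n{n-1}}\le C\gamma^{\frac1{n-1}} .
\]
Replace $f^k_a$ by $\hat f_a=\int_0^{f^k_a}\mathbf 1_I$, and do this for each $a$. Then $|\hat f|\le C/\gamma$, and $\hat f-f^k\in\mathbb Z^s$ outside a set $Z$ with $\int_Z\rho_k\le C\gamma^{1/n}$. Also $d\hat f$ arises from $df^k$ by setting some rows to zero, which does not increase trace norms. Hence $|\alpha+d\hat f|_*\le|du^k|_*+\mathbf 1_Z|\alpha|_*$.

For $r>0$ put $\tilde f^k=\min\bigl(1,(\rho_k/r-1)_+\bigr)\hat f$. This sequence is bounded in $W^{1,1}\cap L^\infty$, because it vanishes where $\rho_k\le r$. The cutoff increases the two integrals by at most
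\[
Cr+C\gamma^{-1}\int_{\{r<\rho_k<2r\}}|\nabla\rho_k| .
\]
The upper limit of the last integral is at most $C|\{r\le\rho\le2r\}|^{1-1/p}$, which tends to zero with $r$. Choose first $\gamma$ and then $r$ small.
\end{proof}

We use three standard facts \cite{AFP, HSU}. Outside an $\mathcal H^{n-1}$-null set, every point is a Lebesgue point of a given $W^{1,1}$ function. The derivative of a $BV$ function vanishes on $\mathcal H^{n-1}$-null sets. At time $\tau$, the operator norm of the heat kernel on $1$-forms is at most $\exp(C\tau)$ times the scalar heat kernel.

\begin{proof}[Proof of Theorem \ref{thm existence}]
\emph{Step 1: a minimizing sequence.} Fix $\delta$ and put $A_k=d\tilde u^k$. We may assume that $\tilde f^k\to\tilde f\in BV\cap L^\infty$ almost everywhere. Let $A$ be the absolutely continuous part of $\alpha+D\tilde f$. By Fatou's lemma, $\bar u+\tilde f=u$ on $\Omega$ outside a set on which $\rho$ has integral at most $\delta$. Outside this set we also have $A=du$ almost everywhere.

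Write $\rho_kA_k=\rho_k\alpha+d(\rho_k\tilde f^k)-\tilde f^kd\rho_k$. These measures converge weakly to
\[
\mathbf A=\rho\alpha+D(\rho\tilde f)-\tilde f\,d\rho=\rho^*(\alpha+D\tilde f),
\]
where $\rho^*$ is the precise representative. The last equality follows by smoothing $\rho$, since $\exp(\tau\Delta)\rho\to\rho^*$ in $W^{1,2}$, boundedly, and $|D\tilde f|$-almost everywhere. By lower semicontinuity, $|\mathbf A|_*(M)\le m+\delta$.

Let $v^\tau=\bar u+\exp(\tau\Delta)\tilde f$. Since $\alpha$ is harmonic, $dv^\tau$ solves the heat equation for $1$-forms with initial value $\alpha+D\tilde f$. Hence $dv^\tau\to A$ almost everywhere as $\tau\to0$, and
\[
|dv^\tau|_*\le\exp(C\tau)\exp(\tau\Delta)|\alpha+D\tilde f|_* .
\]
Using $\dv(\rho E_a)=0$ and the symmetry of the heat kernel, we get
\begin{equation}\label{squeeze}
m=\int\rho\langle E,dv^\tau\rangle\le\int\rho|dv^\tau|_*\le|\mathbf A|_*(M)+o(1)\le m+\delta+o(1).
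\end{equation}
The first two relations hold for every smooth $v\simeq\bar u$. A diagonal sequence with $\delta\to0$ therefore proves (iii), with $E_a$ in place of $e_a$.

\emph{Step 2: convergence of the frames.} By \eqref{squeeze} and Fatou's lemma,
\[
|\mathbf A|_*(M)\ge m,\qquad\int\rho\bigl(|A|_*-\langle E,A\rangle\bigr)\le\delta .
\]
The trace norm is dual to the operator norm. Redefine $E$ on a null set so that it realizes the trace norm of the singular part of $\mathbf A$, and approximate it in $L^1(|\mathbf A|+\mathrm{vol})$. This gives a continuous $X$ of operator norm at most one with
\[
\int|X-E|\le\delta,\qquad\int\langle X,\mathbf A\rangle\ge m-2\delta .
\]
Consequently $\limsup\int\rho_k(|A_k|_*-\langle X,A_k\rangle)\le3\delta$.

Put $P_k=(A_kA_k^T)^{1/2}$. In a basis in which $A_k$ has orthogonal rows $\mu_av_a$, with $|v_a|=1$ and $\mu_a\ge0$,
\[
|A_k-P_kX|^2=\sum_a\mu_a^2|v_a-X_a|^2\le2|A_k|_*\bigl(|A_k|_*-\langle X,A_k\rangle\bigr).
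\]
The Cauchy--Schwarz inequality gives
\begin{equation}\label{close}
\limsup_{k\to\infty}\int\rho_k|A_k-P_kX|\le C\sqrt\delta .
\end{equation}
On the set where $\tilde u^k=u^k$ and the bounds in ($\ast$) hold, we have $|E^k-X|\le C_\gamma\rho_k|A_k-P_kX|+o(1)$. Since $\delta$ and $\gamma$ are arbitrary, $E^k\to E$ in measure on $\Omega$. In particular $EE^T=I$ on $\Omega$.

\emph{Step 3: the limit is the polar frame.} Let $P$ be the absolutely continuous part of the weak limit of the measures $\rho_kP_k$. It is positive semidefinite, and $\int|\rho A-PX|\le C\sqrt\delta$ by \eqref{close}. Let $\vartheta$ be the weak-$*$ limit of $\mathbf 1_{\{\tilde u^k=u^k\}}$, so that $\int\rho(1-\vartheta)\le\delta$.

Every positive definite matrix $G$ with $\det G=1$ satisfies $\tr(GP_k)\ge s(\det P_k)^{1/s}$. By ($\ast$), this gives $\tr(GP)\ge s\vartheta\rho^{1+1/s}$ in the limit. Taking the infimum over a countable dense set of $G$, we find
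\[
(\det P)^{1/s}\ge\vartheta\rho^{1+1/s}.
\]
As $\delta\to0$, we have $\vartheta\to1$, $X\to E$, $A\to du$ and $\rho A-PX\to0$ in measure on $\Omega$. Since $EE^T=I$, the matrices $P/\rho$ converge in measure to a symmetric matrix $S\ge0$ with
\[
du=SE,\qquad\det S\ge\rho>0 .
\]
Thus $du$ has rank $s$, the rows $e_a=E_a$ form its polar frame, and $\sigma=\rho/\det S\in(0,1]$. This proves (i) and (iii).

\emph{Step 4: conclusion.} Since $u^k\in W^{1,n+1}$, the forms $du^k_1\wedge\dots\wedge du^k_s$ are closed and cohomologous to $\alpha_1\wedge\dots\wedge\alpha_s$. Their norm is at most $J_k\le\rho_k$. By ($\ast$) and Step 2 they converge to $\omega$ in measure, and hence in $L^1$. This proves (ii), and shows that $\rho\not\equiv0$.

Finally, $\scal-\cR_k$ is the contraction of the curvature tensor of $M$ with two copies of $I-(E^k)^TE^k$. On $\Omega$ this matrix converges in measure to the projection onto $\ker du$. So on $\Omega$ we have $\cR=\scal$ if $s=n-1$, and $\cR=\scal-2\sec(\ker du)$ if $s=n-2$. Now (iv) is Lemma \ref{lem limit}.
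\end{proof}

\section{Slicings and divergence-free frames}

\begin{proof}[Proof of Corollary \ref{cor slicing}]
Let $\Lambda=\operatorname{diag}(N^{s-a})$, and let $v^j$ be the sequence in (iii). For each fixed $a$ we have
\[
\int\rho\,dv^j_a(e_a)=N^{s-a}\int\rho\,\alpha_a(e_a),\qquad dv^j_a(e_a)\ge-\bigl(|dv^j|_*-\langle E,dv^j\rangle\bigr).
\]
The last expression tends to zero in $L^1(\rho)$. Fatou's lemma thus gives $\int\rho S_{aa}\le CN^{s-a}\int\rho$. So $\hat S=\Lambda^{-1/2}S\Lambda^{-1/2}$ satisfies $\det\hat S\ge\hat\rho$ and
\[
s\int\hat\rho^{1+1/s}\le\int\hat\rho\,\tr\hat S\le C\int\hat\rho .
\]
This bounds $\hat\rho$ in $L^1$, and (iv) then bounds it in $L^\infty\cap W^{1,2}$. The lower bound in $L^1$ follows from (ii).

Outside a set on which $\hat\rho$ has arbitrarily small integral, $\hat S$ lies in a compact set of positive definite matrices independent of $N$. There we factor $\hat S=T_-T_+$, where $T_-$ is lower triangular with positive diagonal and $T_+$ is bounded, unipotent and upper triangular. Then
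\[
S=(\Lambda^{1/2}T_-\Lambda^{1/2})(\Lambda^{-1/2}T_+\Lambda^{1/2}).
\]
The first factor does not affect the Gram--Schmidt process, and the second is $I+O(N^{-1/2})$. Hence $\hat\rho(\nu_a-e_a)\to0$ in $L^1$, and by boundedness in every $L^q$ with $q<\infty$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor spinors}]
The given classes define a map $\bar u:M\to T^{n-1}$ to which Theorem \ref{thm existence} applies. The required fields are $\rho e_1,\dots,\rho e_{n-1}$ and $(*\omega)^\sharp$. The last one is divergence free because $\omega$ is closed. Integrating (iv) gives
\[
\int_M\scal\rho+\frac n{n-1}\frac{|\nabla\rho|^2}\rho\le0 .
\]
If $\scal\ge0$, then $\rho$ is a positive constant and $\scal\equiv0$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AFP} L. Ambrosio, N. Fusco and D. Pallara, \emph{Functions of bounded variation and free discontinuity problems}, Oxford University Press, 2000.

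\bibitem{BZ} Y. Bi and J. Zhu, \emph{Positive scalar curvature obstructions via singular dimension descent}, arXiv:2606.20528.

\bibitem{BHJ} S. Brendle, S. Hirsch and F. Johne, \emph{A generalization of Geroch's conjecture}, Comm. Pure Appl. Math. 77 (2024).

\bibitem{BW} S. Brendle and Y. Wang, \emph{A dimension descent scheme for the positive mass theorem in arbitrary dimension}, preprint, 2026.

\bibitem{Campanato} S. Campanato, \emph{On the condition of nearness between operators}, Ann. Mat. Pura Appl. 167 (1994).

\bibitem{CLZ} X. Cheng, A. Lipa and D. Zhou, \emph{Divergence identity for the scalar curvature and rigidity of Codazzi tensors}, arXiv:2601.22437.

\bibitem{DMH} A. Dimakis and F. M\"uller-Hoissen, \emph{On a gauge condition for orthonormal three-frames}, Phys. Lett. A 142 (1989).

\bibitem{Friedrich} M. Friedrich, \emph{A compactness result in $GSBV^p$ and applications to $\Gamma$-convergence for free discontinuity problems}, Calc. Var. Partial Differential Equations 58 (2019).

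\bibitem{GL} M. Gromov and H. B. Lawson, \emph{Spin and scalar curvature in the presence of a fundamental group I}, Ann. of Math. 111 (1980).

\bibitem{HSU} H. Hess, R. Schrader and D. Uhlenbrock, \emph{Kato's inequality and the spectral distribution of Laplacians on compact Riemannian manifolds}, J. Differential Geom. 15 (1980).

\bibitem{Hijazi} O. Hijazi, \emph{A conformal lower bound for the smallest eigenvalue of the Dirac operator and Killing spinors}, Comm. Math. Phys. 104 (1986).

\bibitem{Hirsch} S. Hirsch, \emph{A universal Bochner formula for scalar curvature}, arXiv:2601.10618.

\bibitem{HI} G. Huisken and T. Ilmanen, \emph{The inverse mean curvature flow and the Riemannian Penrose inequality}, J. Differential Geom. 59 (2001).

\bibitem{MWXYZ} Q. Ma, J. Wang, Z. Xie, G. Yu and B. Zhu, \emph{Positive scalar curvature and higher $\widehat A$-genera}, arXiv:2612.11678.

\bibitem{Milnor} J. Milnor, \emph{Curvatures of left invariant metrics on Lie groups}, Adv. Math. 21 (1976).

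\bibitem{Nester} J. M. Nester, \emph{A gauge condition for orthonormal three-frames}, J. Math. Phys. 30 (1989).

\bibitem{OAI} OpenAI, \emph{Positive scalar curvature forces rational inessentiality}, preprint, 2026, github.com/openai/math.

\bibitem{SY79} R. Schoen and S.-T. Yau, \emph{On the structure of manifolds with positive scalar curvature}, Manuscripta Math. 28 (1979).

\bibitem{SY22} R. Schoen and S.-T. Yau, \emph{Positive scalar curvature and minimal hypersurface singularities}, Surv. Differ. Geom. 24, International Press, 2022.

\bibitem{Stern} D. Stern, \emph{Scalar curvature and harmonic maps to $S^1$}, J. Differential Geom. 122 (2022).

\end{thebibliography}

\end{document}
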